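\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\newcommand\CC{{\mathbb{C}}}
\newcommand\QQ{{\mathbb{Q}}}
\newcommand\FF{{\mathbb{F}}}
\newcommand\EE{{\mathbb{E}}}

\title{On a growth gap for Koszul algebras,\\ and a division algebra that is not linear sofic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\hrulefill

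\begin{abstract}
We prove that generic Koszul algebras of global dimension two with enough relations satisfy, in characteristic zero, an analogue of Kazhdan's property (T).
Given $\varepsilon>0$ there is $\gamma>0$ such that, for $n$ large, a very general algebra with $n$ generators and at least $n^{2-\gamma}$ quadratic relations has the following property:
in any module without trivial submodules, the generators expand the dimension of every finite dimensional subspace by a factor of at least $n^{1-\varepsilon}$.
Hence there are finitely presented Golod--Shafarevich algebras all of whose infinite dimensional quotients have exponential growth.
This answers in the negative the finitely presented case of a problem of E.~Zelmanov.
Using the Koszul bimodule resolution, we then embed some of these algebras in division algebras.
We obtain a finitely generated division algebra over $\CC$ that is not linear sofic, and thus an integer valued Sylvester rank function on a free algebra that is not a limit of finite dimensional ones.
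\end{abstract}

\hrulefill

\section{Introduction}

The Koszul property was defined by S.~Priddy for quadratic algebras \cite{P}.
It was extended by R.~Berger to homogeneous algebras \cite{B}, and by E.~Herscovich to connected graded algebras, under the name of multi-Koszul property \cite{H}.
From the homological point of view the simplest multi-Koszul algebras are those of global dimension two, whose minimal bimodule resolution can be read from the presentation (see \cite{H}, Section 3).
They are also abundant: D.~Anick showed that a generic algebra with $n$ generators and $r \leq n^{2}/4$ quadratic relations has global dimension at most two (see \cite{A2}, or \cite{PP}, Ch.~6).
The resolution says little, however, about the quotients and the representations of these algebras.
This article deals with two questions about them.

The first one concerns small quotients.
An algebra with $n$ generators and $r<n^{2}/4$ quadratic relations is a \emph{Golod--Shafarevich algebra}, and it remains infinite dimensional after imposing many further relations (see the survey \cite{E2}).
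E.~Zelmanov asked in \cite{Ze} whether every Golod--Shafarevich algebra has an infinite dimensional quotient of finite Gelfand--Kirillov dimension.
A.~Smoktunowicz found a counterexample with infinitely many relations \cite{S1}, following the discovery by M.~Ershov of Golod--Shafarevich groups with property (T) \cite{E1}.
On the other hand, such quotients exist if the relations are few compared with their degrees (see \cite{BS,S2}), and the finitely presented case was left open.
We show that the answer is negative for quadratic algebras over any field of characteristic zero, and even for generic Koszul algebras with $n^{2-\gamma}$ relations (see Theorem \ref{thm:generic} and Corollary \ref{cor:zelmanov}).
Every infinite dimensional quotient has in fact growth rate at least $n^{1-\varepsilon}$, whereas that of the free algebra is $n$.
This may be compared with the theorem of A.~\.Zuk that random groups with enough relators have property (T) \cite{Zu}.

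The second question concerns approximate representations.
Following G.~Arzhantseva and L.~P\u{a}unescu \cite{AP}, an algebra over a field $k$ is \emph{linear sofic} if it embeds in an ultraproduct of matrix algebras over $k$, taken with respect to the normalized rank.
Such an algebra is stably finite, and B.~Greenfeld showed that the converse fails \cite{Gr}.
A division algebra carries its own rank function, so no argument using only the formal properties of rank can prevent it from being linear sofic.
The question whether all Sylvester rank functions are limits of finite dimensional ones is the rank analogue of the embedding problem of A.~Connes (see \cite{El,J} for these notions).
We prove that some of the previous Koszul algebras generate division algebras that are not linear sofic (see Theorem \ref{thm:division}).
To our knowledge these are the first such division algebras.
Concretely, we obtain finitely many quadratic equations with complex coefficients that have a solution in invertible elements of a division algebra over $\CC$, but have no solution in invertible complex matrices, even up to errors of small relative rank.

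The proof uses two degenerations of one generic algebra.
The first is a pseudorandom algebra with relations in two degrees, whose modules we study by means of Hermitian metrics.
The second is a tensor product of two free algebras, whose deformations extend to its field of fractions.
Several of the tools are well known.
Lemma \ref{lem:scaling} is a variant of the balanced metrics of A.~King \cite{K} and of the operator scaling of L.~Gurvits \cite{Gu}.
The idea of rescaling first and then bounding ranks by moments appears in \cite{BDWY}, and spectral gaps were used to expand dimensions in \cite{LZ}.
The matrices of Lemma \ref{lem:weyl} come from \cite{AS}, and the moment computation in Lemma \ref{lem:design} is the usual one for noncommutative $\Lambda(4)$-sets \cite{Ha}.
Because of the Hermitian metrics, we obtain no growth gap in positive characteristic.
We make no attempt to optimize $\gamma$.

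The article is organized in the following way.
Section \ref{sec:prel} contains the facts on Kronecker modules that we need.
In Section \ref{sec:gap} we define the growth gap, construct algebras having it, and deduce that generic quadratic algebras have it.
The division algebra is built in Section \ref{sec:div}.

In what follows $k$ is a field of characteristic zero with algebraic closure $\bar{k}$, and $V$ is a finite dimensional vector space with a fixed basis $x_{1},x_{2},\dots$, placed in degree $1$.
Algebras and their morphisms are unital and $k$-linear, and modules are right modules.
For a map $a$ between Hermitian spaces, $a^{*}$ is the adjoint and $\|a\|^{2}=\tr(a^{*}a)$.

\section{Preliminaries on Kronecker modules}
\label{sec:prel}

A \emph{Kronecker module} $(E,F)$ consists of two finite dimensional vector spaces and a linear map $E\otimes V\to F$.
We write $a_{i}:E\to F$ for the action of $x_{i}$.
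Given subspaces $E'\subseteq E$ and $U\subseteq V$, we write $E'U$ for the image of $E'\otimes U$.
A \emph{quotient} of $(E,F)$ is a pair $(E/E',F/F')$ with $E'V\subseteq F'$.
We say that $(E,F)$ has
\begin{align*}
\text{\emph{slope at most $u$}} &\quad\text{if } \dim (F/E'V)\leq u\dim (E/E') \text{ for all } E'\subseteq E,\\
\text{\emph{slope at least $u$}} &\quad\text{if } \dim (E'V)\geq u\dim E' \text{ for all } E'\subseteq E.
\end{align*}
The first condition implies that $EV=F$ and $\dim F\leq u\dim E$.
If $E\neq 0$, the \emph{ratio} of $(E,F)$ is $\dim F/\dim E$, and $(E,F)$ is \emph{semistable} if it has slope at least its ratio.
It then also has slope at most its ratio.

\begin{fact}
\label{fact:slopes}
Let $(E,F)$ be a Kronecker module and $u>0$.
\begin{itemize}
\item[(i)] If $(E,F)$ has slope at most $u$, so do its quotients.
\item[(ii)] If $E'\neq 0$ minimizes $\dim (E'V)/\dim E'$, then $(E',E'V)$ is semistable.
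\item[(iii)] If $EV=F$ and $(E,F)$ does not have slope at most $u$, then it has a quotient $(\bar{E},\bar{F})$ of slope at least $u$ with $\bar{E}\neq 0$.
\item[(iv)] If $(E,F)$ has slope at least $u$, then the dual $(F^{*},E^{*})$ has slope at most $1/u$.
\end{itemize}
\end{fact}
\begin{proof}
Items (i) and (ii) are clear.
For (iii), choose $E'$ maximizing $\dim(F/E'V)-u\dim(E/E')$.
The maximum is positive, so $E'\neq E$, and maximality says that $(E/E',F/E'V)$ has slope at least $u$.
For (iv), let $G\subseteq F^{*}$ and let $E'\subseteq E$ be the annihilator of $GV$.
Then $G$ annihilates $E'V$, so $\dim(E^{*}/GV)=\dim E'\leq \dim(E'V)/u\leq \dim(F^{*}/G)/u$.
\end{proof}

\begin{lemma}
\label{lem:scaling}
Let $(E,F)$ be a complex Kronecker module of slope at most $u$, and let $b>u$.
There are Hermitian metrics on $E$ and $F$ such that $\sum_{i}a_{i}a_{i}^{*}=1$ and $\sum_{i}a_{i}^{*}a_{i}\leq b$.
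\end{lemma}
\begin{proof}
We may assume that $F\neq0$. Fix arbitrary metrics.
For a positive definite operator $X\leq 1$ on $E$, set $\Phi(X)=\sum_{i}a_{i}Xa_{i}^{*}$, which is positive definite because $EV=F$, and
\[ \varphi(X)=\log\det\Phi(X)-b\log\det X. \]
We first show that $\varphi$ attains its minimum.
Let $e_{1},\dots,e_{h}$ be an orthonormal basis of $E$, let $E_{j}$ be the span of its first $j$ vectors, and let $d_{j}=\dim(E_{j}V/E_{j-1}V)$.
The slope condition gives
\begin{equation}
\label{eq:tails}
 d_{j}+\dots+d_{h}\leq u(h-j+1) \quad\text{for all } j.
\end{equation}
Among the vectors $a_{i}e_{j}$ choose a basis of $F$ having $d_{j}$ vectors with second index $j$.
Its determinant stays bounded away from zero when the orthonormal basis is slightly moved.
By compactness of the unitary group, there is therefore $c>0$ such that every orthonormal basis admits a choice of this kind, with multiplicities $d_{j}$ satisfying \eqref{eq:tails}, whose determinant has squared modulus at least $c$.

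Apply this to an eigenbasis of $X$, with eigenvalues $\exp(-\mu_{j})$ and $0\leq\mu_{1}\leq\dots\leq\mu_{h}$.
The Cauchy--Binet formula and summation by parts give
\[ \log\det\Phi(X)\geq\log c-\sum_{j}d_{j}\mu_{j}\geq \log c-u\sum_{j}\mu_{j}. \]
So $\varphi(X)\geq\log c+(b-u)\sum_{j}\mu_{j}$, and $\varphi$ has a minimum at some $X$.

Set $\tilde{a}_{i}=\Phi(X)^{-1/2}a_{i}X^{1/2}$, which amounts to changing the two metrics.
Then $\sum_{i}\tilde{a}_{i}\tilde{a}_{i}^{*}=1$.
For $Z\geq 0$, the derivative of $\varphi(X^{1/2}(1-tZ)X^{1/2})$ at $t=0$ is $b\tr Z-\tr(Z\sum_{i}\tilde{a}_{i}^{*}\tilde{a}_{i})$.
It is nonnegative by minimality, so $\sum_{i}\tilde{a}_{i}^{*}\tilde{a}_{i}\leq b$.
\end{proof}

\section{Algebras with a growth gap}
\label{sec:gap}

\subsection{The definition of the growth gap}

Let $A=T(V)/I$, with $I$ a homogeneous ideal.
If $M$ is a graded $A$-module generated by a finite dimensional component $M_{0}$, we call the Kronecker module $(M_{j-1},M_{j})$ the \emph{$j$-th step} of $M$.

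\begin{definition}
\label{def:gap}
Let $u\geq 1$.
We say that $A$ has a \emph{gap of size $u$} if there is $c\geq 1$ with the following property.
Let $M$ be a graded module over $A\otimes\bar{k}$, generated by a finite dimensional component $M_{0}$, whose first step is semistable of ratio at most $u$.
Then
\begin{equation}
\label{eq:decay}
 \dim M_{j}\leq c\,2^{-j}\dim M_{0}\quad\text{for all } j\geq 0.
\end{equation}
\end{definition}

It is essential that $c$ does not depend on $\dim M_{0}$.
A gap of size $u$ is also a gap of any smaller size, and it is inherited by graded quotients of $A$, including those obtained by killing some generators.

\begin{proposition}
\label{prop:consequences}
Suppose that $A$ has a gap of size $u$, and let $N$ be any $A$-module, graded or not.
\begin{itemize}
\item[(i)] If no nonzero element of $N$ is killed by $V$, then $\dim EV>u\dim E$ for every finite dimensional subspace $0\neq E\subseteq N$.
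\item[(ii)] For $e\in N$, either $eA_{j}=0$ for some $j$, or $\dim eA_{j}\geq u^{j}$ for all $j$.
\item[(iii)] Suppose that $\dim V=n$ and that $I$ is generated by $\rho_{1},\dots,\rho_{r}\in V\otimes V$, with $r\geq1$.
There is $\kappa>0$ such that, for every $h$ and every tuple $X=(X_{1},\dots,X_{n})$ of $h\times h$ matrices over $\bar{k}$,
\begin{equation}
\label{eq:rank}
 \dim\Ker X_{1}+\sum_{\nu=1}^{r}\rk\rho_{\nu}(X)\geq\kappa h.
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
We may assume that $k=\bar{k}$.
If (i) fails, Fact \ref{fact:slopes} (ii) provides $E\neq0$ with $(E,EV)$ semistable of ratio at most $u$.
Applying \eqref{eq:decay} to the external direct sum $\bigoplus_{j}EA_{j}$, we get $EA_{j}=0$ for large $j$, against the hypothesis.
For (ii), apply (i) repeatedly to the quotient of $N$ by the submodule of elements killed by some $A_{j}$.

For (iii), fix $j$ with $c\,2^{-j}\leq 1/2$, and assume first that $X_{1}$ is invertible.
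Let $\tilde{M}$ be the graded $T(V)$-module equal to $k^{h}$ in each nonnegative degree, on which $x_{i}$ acts by $X_{i}$, and set $M=\tilde{M}/\tilde{M}_{0}I$.
This is an $A$-module generated by $M_{0}$.
Its first step $(k^{h},k^{h})$ is semistable of ratio $1$, because $X_{1}$ is injective.
Now $I_{j}$ is spanned by the elements $w\rho_{\nu}w'$, where there are at most $jn^{j}$ pairs of words $(w,w')$.
Hence
\[ h-jn^{j}\sum_{\nu}\rk\rho_{\nu}(X)\leq\dim M_{j}\leq h/2. \]
In general, $X_{1}$ becomes invertible after adding a matrix of rank $\dim\Ker X_{1}$, and this changes each $\rho_{\nu}(X)$ by a matrix of at most twice that rank.
So \eqref{eq:rank} holds with $\kappa=1/(4rjn^{j})$.
\end{proof}

\subsection{Auxiliary results on two families of relations}

In this subsection $k=\CC$, and $m=\dim V\geq 4$ is a power of $2$.
The first family of relations prevents the slope of a module from increasing quickly.
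Fix $C\geq 1$, and set
\[ \lambda=\sqrt{C}/m,\qquad d=\lceil 6m^{2}(\log m)/C\rceil. \]

\begin{lemma}
\label{lem:weyl}
There are integer $m\times m$ matrices $W^{1},\dots,W^{d}$ such that
\begin{equation}
\label{eq:weyl}
 \frac{1}{d}\sum_{\nu=1}^{d}W^{\nu}_{ij}W^{\nu}_{i'j'}=\frac{\delta_{ii'}\delta_{jj'}}{m}+\Delta_{(i,i'),(j,j')},
\end{equation}
where the $m^{2}\times m^{2}$ matrix $\Delta$ has operator norm at most $\lambda$.
\end{lemma}
\begin{proof}
Index the basis of $\CC^{m}$ by $G=\FF_{2}^{\log_{2}m}$.
For $g=(g',g'')\in G^{2}$, define $W_{g}e_{i}=(-1)^{g''\cdot i}e_{i+g'}$.
These orthogonal matrices form an orthogonal basis of the space of matrices.
Moreover, $W_{g}W_{f}W_{g}^{-1}=\chi_{f}(g)W_{f}$, where $\chi_{f}:G^{2}\to\{\pm1\}$ is a character that is trivial only for $f=0$.
Take $W^{\nu}=W_{g_{\nu}}$, with $g_{1},\dots,g_{d}$ independent and uniform.
The left member of \eqref{eq:weyl} is the matrix of $X\mapsto d^{-1}\sum_{\nu}W^{\nu}X(W^{\nu})^{-1}$, and the first term on the right is the orthogonal projection onto $\CC W_{0}$.
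So the norm of $\Delta$ is the maximum of $|d^{-1}\sum_{\nu}\chi_{f}(g_{\nu})|$ over $f\neq 0$.
By Hoeffding's inequality, it exceeds $\lambda$ with probability at most $2m^{2}\exp(-d\lambda^{2}/2)\leq 2/m<1$.
\end{proof}

We fix such matrices, and consider the quadratic relations
\begin{equation}
\label{eq:quadrics}
 \sum_{i,j}W^{\nu}_{ij}\,x_{i}x_{j}=0,\qquad \nu=1,\dots,d.
\end{equation}

\begin{lemma}
\label{lem:concave}
Let $M_{0}\oplus M_{1}\oplus M_{2}$ be a finite dimensional graded $T(V)$-module satisfying \eqref{eq:quadrics}, such that $(M_{0},M_{1})$ has slope at most $u>0$.
\begin{itemize}
\item[(i)] If $M_{1}\neq 0$ and $(M_{1},M_{2})$ has slope at least $v>0$, then $v\leq Cu$.
\item[(ii)] If $M_{1}V=M_{2}$, then $(M_{1},M_{2})$ has slope at most $Cu$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), take $u'>u$ and $0<v'<v$.
Apply Lemma \ref{lem:scaling} to $(M_{0},M_{1})$ and, by Fact \ref{fact:slopes} (iv), to the dual of $(M_{1},M_{2})$.
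In orthonormal bases, the two actions are given by matrices $a_{i}$ and $b_{j}$ with
\[ \sum_{i} a_{i}a_{i}^{*}=1,\qquad \sum_{i} a_{i}^{*}a_{i}\leq u',\qquad \sum_{j} b_{j}^{*}b_{j}=1,\qquad \sum_{j} b_{j}b_{j}^{*}\leq 1/v'. \]
The two metrics obtained on $M_{1}$ may differ.
Diagonalizing them simultaneously, we may assume that the change of basis is a positive diagonal matrix $g$, so $x_{i}x_{j}$ acts by $b_{j}ga_{i}$.
Set $P_{ii'}=g^{1/2}a_{i}a_{i'}^{*}g^{1/2}$ and $Q_{jj'}=g^{1/2}b_{j'}^{*}b_{j}g^{1/2}$.
By \eqref{eq:weyl} and \eqref{eq:quadrics},
\[ 0=\frac{1}{d}\sum_{\nu}\Big\|\sum_{i,j}W^{\nu}_{ij}\,b_{j}ga_{i}\Big\|^{2}
 =\frac{\tr g^{2}}{m}+\sum_{i,i',j,j'}\Delta_{(i,i'),(j,j')}\tr(P_{ii'}Q_{jj'}), \]
and therefore
\begin{equation}
\label{eq:cs}
 \frac{\tr g^{2}}{m}\leq\lambda\Big(\sum_{i,i'}\|P_{ii'}\|^{2}\Big)^{1/2}\Big(\sum_{j,j'}\|Q_{jj'}\|^{2}\Big)^{1/2}.
\end{equation}
Let $a$ be the column matrix with blocks $a_{i}$.
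Since $a^{*}a\leq u'$, also $aa^{*}\leq u'$, so
\[ \Big(\sum_{i}a_{i}^{*}ga_{i}\Big)^{2}=a^{*}(1\otimes g)aa^{*}(1\otimes g)a\leq u'\sum_{i}a_{i}^{*}g^{2}a_{i}. \]
Taking traces gives $\sum\|P_{ii'}\|^{2}\leq u'\tr g^{2}$.
The same computation for the $b_{j}^{*}$ gives $\sum\|Q_{jj'}\|^{2}\leq (\tr g^{2})/v'$.
As $\tr g^{2}>0$, \eqref{eq:cs} yields $v'\leq m^{2}\lambda^{2}u'=Cu'$, which proves (i).

If (ii) fails, there is $v>Cu$ such that $(M_{1},M_{2})$ does not have slope at most $v$.
The quotient given by Fact \ref{fact:slopes} (iii), together with $M_{0}$, then contradicts (i).
\end{proof}

The second family of relations prevents the slope from remaining approximately constant.
Fix an integer $1\leq s\leq m$, and distinct elements $\omega_{pi}\in\FF_{m^{2}}$, for $1\leq p\leq s$ and $1\leq i\leq m$.
For each of the $m^{8}$ polynomials $\alpha$ of degree at most $3$ over $\FF_{m^{2}}$, define
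\[ \sigma_{pi}=(-1)^{\operatorname{Tr}\alpha(\omega_{pi})},\qquad v_{p}=\sum_{i}\sigma_{pi}x_{i},\qquad U_{\alpha}=\operatorname{span}(v_{1},\dots,v_{s})\subseteq V, \]
where $\operatorname{Tr}$ is the trace to $\FF_{2}$.
We write $\EE$ for the average over $\alpha$.
By interpolation, any four of the signs $\sigma_{pi}$ are independent and uniform.

\begin{lemma}
\label{lem:design}
Let $(E,F)$ have slope at most $b/2$, where $b\geq 1$.
For each $\alpha$, let $E_{\alpha}\subseteq E$ be an arbitrary subspace.
Then
\[ \EE\codim_{F}(E_{\alpha}U_{\alpha})\leq 3b\,\EE\codim_{E}E_{\alpha}+\frac{4b}{s}\dim F. \]
\end{lemma}
\begin{proof}
Choose metrics as in Lemma \ref{lem:scaling}, and set $T=\sum_{i}a_{i}^{*}a_{i}$, so $T\leq b$ and $\tr T=\dim F$.
Let $a(v_{p})$ be the action of $v_{p}$, and put
\[ S_{\alpha}=\frac1s\sum_{p}a(v_{p})a(v_{p})^{*},\qquad T_{\alpha}=\frac1s\sum_{p}a(v_{p})^{*}a(v_{p}). \]
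The products $\sigma_{pi}\sigma_{pi'}$, for $i<i'$, are orthonormal functions of $\alpha$.
Hence
\[ \EE\|S_{\alpha}-1\|^{2}=\frac1s\sum_{i<i'}\|a_{i}a_{i'}^{*}+a_{i'}a_{i}^{*}\|^{2}\leq\frac2s\sum_{i,i'}\|a_{i}a_{i'}^{*}\|^{2}=\frac2s\tr T^{2}\leq\frac{2b}{s}\dim F, \]
and in the same way $\EE\|T_{\alpha}-T\|^{2}\leq (2/s)\dim F$.

Fix $\alpha$.
Let $Q$ and $P$ be the orthogonal projections onto $E_{\alpha}^{\perp}$ and $(E_{\alpha}U_{\alpha})^{\perp}$, of ranks $\delta$ and $\delta'$ respectively.
Since $Pa(v_{p})=Pa(v_{p})Q$, we have $\tr(PS_{\alpha})\leq\tr(QT_{\alpha})$.
By the Cauchy--Schwarz inequality,
\[ \delta'\leq\sqrt{\delta'}\,\|S_{\alpha}-1\|+b\delta+\sqrt{\delta}\,\|T_{\alpha}-T\|. \]
The inequality of arithmetic and geometric means now gives
$\delta'\leq 3b\delta+\|S_{\alpha}-1\|^{2}+\|T_{\alpha}-T\|^{2}/b$.
The lemma follows by averaging.
\end{proof}

\subsection{The construction of algebras with a growth gap}

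\begin{proposition}
\label{prop:mixed}
Keep the notation of the previous subsection.
Let $\ell\geq 2$ be an integer, let $u\geq1$, set $H=2C^{\ell}$, and assume that
\begin{equation}
\label{eq:s}
 4Hu(3H^{2})^{\ell}<s\leq m.
\end{equation}
Let $I$ be the ideal generated by the relations \eqref{eq:quadrics} and by all the spaces $U_{\alpha}^{\otimes\ell}$.
Then $A=T(V)/I$ has a gap of size $u$.
\end{proposition}
\begin{proof}
Let $M$ be a graded $A$-module generated by a finite dimensional component $M_{0}$, and let $1/H\leq w\leq u$.
We claim that \emph{if the first step of $M$ has slope at most $w$, then its $\ell$-th step has slope at most $w/2$}.

Suppose otherwise.
By Fact \ref{fact:slopes} (iii), the $\ell$-th step has a quotient $(N_{\ell-1},N_{\ell})$ of slope at least $w/2$, with $N_{\ell-1}\neq0$.
For $j=\ell-2,\dots,0$, let $N_{j}$ be the quotient of $M_{j}$ by the space of elements $e$ such that $eV$ maps to zero in $N_{j+1}$.
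Then $N=N_{0}\oplus\dots\oplus N_{\ell}$ is a quotient module of $M$, and all these components are nonzero.
By Lemma \ref{lem:concave} (ii), the $j$-th step of $N$ has slope at most $C^{j-1}w$.

It also has slope at least $w/(2C^{\ell-j})$, as we see by descending induction.
Indeed, for $j<\ell$, choose $0\neq E\subseteq N_{j-1}$ minimizing $\theta=\dim EV/\dim E$.
By construction $EV\neq 0$, and $(E,EV)$ has slope at most $\theta$.
Lemma \ref{lem:concave} (i), applied to $E\oplus EV\oplus N_{j+1}$, gives $C\theta\geq w/(2C^{\ell-j-1})$.
So each of the $\ell$ steps of $N$ has slope at least $w/H$ and at most $Hw/2$.

Let $\eta_{j}$ be the average over $\alpha$ of $\codim_{N_{j}}(N_{0}U_{\alpha}^{j})/\dim N_{j}$.
Then $\eta_{0}=0$.
We have $\dim N_{j-1}\leq (H/w)\dim N_{j}$, so Lemma \ref{lem:design} with $b=Hw$ gives
\[ \eta_{j}\leq 3H^{2}\eta_{j-1}+4Hu/s. \]
Thus $\eta_{\ell}\leq (3H^{2})^{\ell}\cdot 4Hu/s<1$.
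But $U_{\alpha}^{\otimes\ell}\subseteq I$ for all $\alpha$, so $\eta_{\ell}=1$.
This contradiction proves the claim.

Now let the first step of $M$ have slope at most $u$.
Applying the claim to the tails of $M$, we find that the step of index $1+i(\ell-1)$ has slope at most $\max(2^{-i}u,1/H)$, for all $i$.
This bound equals $1/H$ once $i\geq\log_{2}(Hu)$.
By Lemma \ref{lem:concave} (ii), from then on every step has slope at most $C^{\ell}/H=1/2$.
The number of earlier steps does not depend on $M$, and each of them multiplies the dimension by at most $m$.
This proves \eqref{eq:decay}.
\end{proof}

We now pass to a quadratic algebra by a Veronese construction.

\begin{proposition}
\label{prop:quadratic}
For every $0<\varepsilon<1$ there are $\gamma>0$ and $n_{0}$ such that, for all $n\geq n_{0}$, some complex algebra with $n$ generators and at most $n^{2-\gamma}$ quadratic relations, all with rational coefficients, has a gap of size $n^{1-\varepsilon}$.
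\end{proposition}
\begin{proof}
Set $\ell=\lceil 18/\varepsilon\rceil$ and $\beta=\varepsilon/(3\ell(2\ell+1))$.
Let $m$ be a power of $2$ with $n\leq m^{\ell}\leq 2^{\ell}n$, and take
\[ C=m^{\beta},\qquad u=m^{1-\varepsilon},\qquad s=\lfloor m^{1-\varepsilon/2}\rfloor. \]
The left member of \eqref{eq:s} is $O(m^{1-2\varepsilon/3})$, so for $n$ large the algebra $A=T(V)/I$ of Proposition \ref{prop:mixed} has a gap of size $u$, say with constant $c$.
It has $d$ quadratic relations and at most $m^{8}s^{\ell}\leq m^{\ell-1}$ relations of degree $\ell$.
Hence
\[ \dim I_{2\ell}\leq 2\ell\,(d\,m^{2\ell-2}+m^{2\ell-1})=O(m^{2\ell-\beta}\log m), \]
which is at most $n^{2-\gamma}$ for $\gamma=\beta/(2\ell)$ and $n$ large.
It suffices to show that the quadratic algebra $A'=T(V^{\otimes\ell})/(I_{2\ell})$ has a gap of size $u^{\ell}\geq n^{1-\varepsilon}$, for we may then kill $m^{\ell}-n$ of its generators.

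Let $M'$ be an $A'$-module as in Definition \ref{def:gap}, with ratio at most $u^{\ell}$.
Since $I$ is generated in degrees at most $\ell$, we have $A'/I_{\ell}=\bigoplus_{i}A_{\ell i}$, where $I_{\ell}$ is an ideal of $A'$ concentrated in degree $1$.
So the graded $A$-module $M=M'\otimes_{A'}A$ is generated in degree $0$, and it satisfies $M_{\ell i}=M'_{i}$ for $i\neq 1$, whereas $M_{\ell}$ is a quotient of $M'_{1}$.
By Fact \ref{fact:slopes} (i), every graded quotient $N$ of $M$ satisfies
\begin{equation}
\label{eq:veronese}
 \dim N_{\ell}\leq u^{\ell}\dim N_{0}.
\end{equation}
Therefore, if $N\neq 0$, there is $i<\ell$ with $N_{i}\neq 0$ and $\dim N_{i+1}\leq u\dim N_{i}$.
By Fact \ref{fact:slopes} (ii), there is then $0\neq E\subseteq N_{i}$ with $(E,EV)$ semistable of ratio at most $u$.
The submodule $EA$ has dimension at most $c\,2^{\ell-j}\dim E$ in degree $j$.

Start with $N=M$, and repeatedly replace $N$ by $N/EA$.
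The dimensions of the successive spaces $E$ add up to at most $\sum_{i<\ell}\dim M_{i}\leq\ell m^{\ell}\dim M_{0}$, so the process ends with $N=0$.
We conclude that $\dim M_{j}\leq c\,\ell(2m)^{\ell}2^{-j}\dim M_{0}$ for all $j$.
Together with $\dim M'_{1}\leq m^{\ell}\dim M'_{0}$, this gives \eqref{eq:decay} for $M'$, with a constant independent of $M'$.
\end{proof}

\subsection{The growth gap of generic algebras}

From now on $\dim V=n$.
Let $\mathcal{P}$ be the affine space over $\QQ$ of tuples $\rho=(\rho_{1},\dots,\rho_{r})$ in $V\otimes V$.
We write $I(\rho)$ for the ideal generated by the tuple, and $A(\rho)=T(V)/I(\rho)$.

\begin{theorem}
\label{thm:generic}
Let $\varepsilon$, $\gamma$ and $n_{0}$ be as in Proposition \ref{prop:quadratic}, and let $n\geq n_{0}$ and $r\geq n^{2-\gamma}$.
There are a point $\rho^{0}\in\mathcal{P}(\QQ)$ and countably many closed subsets of $\mathcal{P}$, defined over $\QQ$ and not containing $\rho^{0}$, with the following property.
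For every field $k$ of characteristic zero and every $\rho\in\mathcal{P}(k)$ outside these subsets, $A(\rho)$ has a gap of size $n^{1-\varepsilon}$.
\end{theorem}
\begin{proof}
Let $\rho^{0}$ be the tuple of relations of Proposition \ref{prop:quadratic}, completed with zeros, and let $c$ be the constant of its gap.
Fix integers $e,f,j\geq 1$ with $f\leq n^{1-\varepsilon}e$.
Let $\mathcal{S}$ be the open subset of semistable points in the affine space of Kronecker modules $a:k^{e}\otimes V\to k^{f}$.
We use the theorem of King \cite{K} that, over an algebraically closed field, $\mathcal{S}$ has a good quotient by $\mathrm{GL}_{e}\times\mathrm{GL}_{f}$ which is a projective variety.
It implies that the projection $\mathcal{P}\times\mathcal{S}\to\mathcal{P}$ sends closed invariant subsets to closed subsets.

Given $(\rho,a)\in\mathcal{P}\times\mathcal{S}$, every graded $A(\rho)$-module generated in degree $0$ with first step $a$ is a quotient of a universal one, $M(\rho,a)$.
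Its component of degree $j$ is
\[ M(\rho,a)_{j}=\big(k^{f}\otimes V^{\otimes(j-1)}\big)\big/(a\otimes 1)\big(k^{e}\otimes I(\rho)_{j}\big). \]
This is the cokernel of a matrix whose entries are integer polynomials in $(\rho,a)$.
So the condition $\dim M(\rho,a)_{j}>c\,2^{-j}e$ defines a closed invariant subset of $\mathcal{P}\times\mathcal{S}$.
Its image $Z_{e,f,j}\subseteq\mathcal{P}$ is closed and defined over $\QQ$, and it does not contain $\rho^{0}$, by Proposition \ref{prop:quadratic}.
If $\rho$ lies outside all the $Z_{e,f,j}$, then $A(\rho)$ satisfies Definition \ref{def:gap} with constant $c$, the case of ratio zero being trivial.
\end{proof}

\begin{corollary}
\label{cor:zelmanov}
Let $k$ be a field of characteristic zero, let $n\geq n_{0}$, and let $n^{2-\gamma}\leq r<n^{2}/4$.
There is a Golod--Shafarevich $k$-algebra $A$, with $n$ generators and at most $r$ quadratic relations, such that for every right ideal $J$, homogeneous or not, either $A_{j}\subseteq J$ for some $j$, or
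\[ \dim\,(A_{j}+J)/J\geq n^{(1-\varepsilon)j}\quad\text{for all } j. \]
In particular, all infinite dimensional quotients of $A$ have exponential growth, and $V$ acts nilpotently on every finite dimensional $A$-module.
The same conclusions hold for $A(\rho)$ whenever the coefficients of $\rho$ are algebraically independent over $\QQ$, and in that case $A(\rho)$ is Koszul of global dimension two.
\end{corollary}
\begin{proof}
Theorem \ref{thm:generic} applies to $\rho^{0}$ and to every tuple with algebraically independent coefficients.
Use Proposition \ref{prop:consequences} (ii) for the class of $1$ in $A/J$.
The last assertion is the theorem of Anick recalled in the introduction.
\end{proof}

\begin{remark}
Some lower bound on $r$ is needed.
If $r<n$, a graded module with all components of dimension one can be built degree by degree, since each new step must satisfy only $r$ linear equations in $n$ unknowns.
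On the other hand, two generators suffice if relations of higher degree are allowed.
Identify $V$ with the space of words of length $h$ in two letters, so $n=2^{h}$, and take $r=\lceil n^{2-\gamma}\rceil$.
Then $\rho$ defines an algebra $\tilde{A}$ on two generators with $r$ relations of degree $2h$, and $A(\rho)=\bigoplus_{j}\tilde{A}_{hj}$.
So every infinite dimensional quotient of $\tilde{A}$ has growth rate at least $2^{1-\varepsilon}$.
For $h$ large $\tilde{A}$ is Golod--Shafarevich, because $1-2t+rt^{2h}<0$ at $t=2^{-1+\gamma/4}$.
\end{remark}

\section{The division algebra of a generic Koszul algebra}
\label{sec:div}

Write $n=p+q$ with $p,q\geq 1$, and rename the basis of $V$ as $y_{1},\dots,y_{p},z_{1},\dots,z_{q}$.
Let $k_{0}$ be an algebraically closed field of characteristic zero, and let
\[ B=k_{0}\langle y_{1},\dots,y_{p}\rangle\otimes k_{0}\langle z_{1},\dots,z_{q}\rangle. \]
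This is a Koszul algebra of global dimension two.
Its space of relations $R$ has as a basis the $pq$ commutators $[z_{j},y_{i}]$.

\subsection{The Hochschild cohomology of a field of fractions}

A morphism of algebras $S\to S'$ is a \emph{homological epimorphism} if the multiplication $S'\otimes^{\mathbf{L}}_{S}S'\to S'$ is a quasi-isomorphism.
Such morphisms are closed under composition, and under tensoring over the base field with a fixed algebra.

We shall use the following classical facts.
If $K$ is a division algebra, then $S=K\otimes k_{0}\langle y_{1},\dots,y_{p}\rangle$ is a free ideal ring, and in particular hereditary.
Its universal localization $S'$ at all full matrices is a division algebra containing $S$ (see \cite{C}, Ch.~2 and 7).
Moreover, every universal localization satisfies $S'\otimes_{S}S'=S'$ and $\Tor_{1}^{S}(S',S')=0$ (see \cite{Sc}, Ch.~4).
Since $S$ is hereditary, $S\to S'$ is a homological epimorphism.

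\begin{lemma}
\label{lem:hochschild}
The algebra $B$ embeds in a division $k_{0}$-algebra $D_{0}$ such that $\mathrm{HH}^{3}(D_{0},D_{0})=0$, and such that every family $(c_{ij})\in D_{0}^{pq}$ has the form
\begin{equation}
\label{eq:cocycle}
 c_{ij}=\phi(z_{j},y_{i})-\phi(y_{i},z_{j})+[\xi(z_{j}),y_{i}]+[z_{j},\xi(y_{i})],
\end{equation}
for some normalized Hochschild $2$-cocycle $\phi$ of $D_{0}$ and some linear map $\xi:V\to D_{0}$.
\end{lemma}
\begin{proof}
Apply the previous facts first to $k_{0}\langle z_{1},\dots,z_{q}\rangle$, obtaining a division algebra $K$, and then to $K\otimes k_{0}\langle y_{1},\dots,y_{p}\rangle$, obtaining $D_{0}$.
The composition $B\to K\otimes k_{0}\langle y_{1},\dots,y_{p}\rangle\to D_{0}$ is an injective homological epimorphism.
If $P_{\bullet}$ is a projective bimodule resolution of $B$, then $D_{0}\otimes_{B}P_{\bullet}\otimes_{B}D_{0}$ computes $\Tor^{B}_{\bullet}(D_{0},D_{0})$, so it is a projective bimodule resolution of $D_{0}$.
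Taking the bar resolution for $P_{\bullet}$, we see that the restriction
\[ \mathrm{HH}^{\bullet}(D_{0},D_{0})\longrightarrow\mathrm{HH}^{\bullet}(B,D_{0}) \]
is an isomorphism.
We compute its target with the Koszul bimodule resolution (see \cite{H}, Section 3)
\[ 0\longrightarrow B\otimes R\otimes B\longrightarrow B\otimes V\otimes B\longrightarrow B\otimes B\longrightarrow B\longrightarrow 0, \]
which is a subcomplex of the bar resolution.
It shows that $\mathrm{HH}^{3}$ vanishes.
It also identifies $\mathrm{HH}^{2}(B,D_{0})$ with the quotient of $\Hom(R,D_{0})=D_{0}^{pq}$ by the families $[\xi(z_{j}),y_{i}]+[z_{j},\xi(y_{i})]$, the class of a cocycle being given by its restriction to $R\subseteq V\otimes V$.
The surjectivity of the restriction in degree $2$ is then \eqref{eq:cocycle}.
\end{proof}

Let $\Omega=\bigcup_{e\geq1}k_{0}(\!(t^{1/e})\!)$ be the field of Puiseux series, which is algebraically closed.

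\begin{proposition}
\label{prop:embedding}
Let $\psi_{ij}\in V\otimes V$ be arbitrary elements with coefficients in $k_{0}$.
The $\Omega$-algebra generated by $V$ with the $pq$ relations
\begin{equation}
\label{eq:deformed}
 [z_{j},y_{i}]+t\,\psi_{ij}=0
\end{equation}
has the same Hilbert series as $B$, and it embeds in a division $\Omega$-algebra.
\end{proposition}
\begin{proof}
We construct an associative product $\mu_{0}+t\mu_{1}+\cdots$ on $D_{0}[[t]]$, where $\mu_{0}$ is the product of $D_{0}$ and the other $\mu_{N}$ are normalized $2$-cochains.
At the same time we construct lifts of the $y_{i}$ and $z_{j}$ to $D_{0}[[t]]$ satisfying \eqref{eq:deformed}.
Suppose that this has been done modulo $t^{N}$, the case $N=1$ being the inclusion $B\subseteq D_{0}$.
By \cite{Ge}, the obstruction to extending the product modulo $t^{N+1}$ lies in $\mathrm{HH}^{3}(D_{0},D_{0})=0$, and any $2$-cocycle may be added to the term $\mu_{N}$ of an extension.
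Choose an extension, and extend the lifts arbitrarily.
The left members of \eqref{eq:deformed} then take values $t^{N}c_{ij}$ modulo $t^{N+1}$.
Write $c_{ij}$ as in \eqref{eq:cocycle}.
After subtracting $\phi$ from $\mu_{N}$, and $t^{N}\xi(v)$ from the lift of each generator $v$, the relations hold modulo $t^{N+1}$.
This completes the induction.

For $e\geq1$, set $O_{e}=k_{0}[[t^{1/e}]]$, and let $\mathcal{D}_{e}$ be $D_{0}[[t^{1/e}]]$ with the product just constructed.
By completeness, an element of $\mathcal{D}_{e}$ with nonzero constant term is invertible.
So $\mathcal{D}_{e}[t^{-1}]$ is a division algebra, and the union of these algebras is a division $\Omega$-algebra.

Let $\mathcal{A}_{e}$ be the $O_{e}$-algebra with relations \eqref{eq:deformed}.
The morphism $\mathcal{A}_{e}\to\mathcal{D}_{e}$ reduces modulo $t^{1/e}$ to the inclusion $B\subseteq D_{0}$, and $\mathcal{D}_{e}$ has no $O_{e}$-torsion.
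Hence its kernel lies in $\bigcap_{N}t^{N}\mathcal{A}_{e}$.
This intersection is zero, since each homogeneous component of $\mathcal{A}_{e}$ is a finitely generated $O_{e}$-module.
These components are therefore torsion free, so they are free of the same ranks as those of $B$.
The proposition follows after inverting $t$ and taking the union over $e$.
\end{proof}

\subsection{The failure of linear soficity}

Given a nonprincipal ultrafilter $\omega$ and positive integers $h_{i}$, the \emph{rank ultraproduct} of the matrix algebras $M_{h_{i}}(k)$ is the quotient of $\prod_{i}M_{h_{i}}(k)$ by the ideal of sequences $(X^{i})$ with $\lim_{\omega}\rk(X^{i})/h_{i}=0$.
A $k$-algebra is linear sofic if it embeds in one of these.

\begin{theorem}
\label{thm:division}
Let $k$ be a field of characteristic zero which is not algebraic over $\QQ$, for instance $k=\CC$.
For all sufficiently large $n$ there is a Koszul $k$-algebra $A$ of global dimension two, with $n$ generators and $\lfloor n^{2}/4\rfloor$ relations, having the following properties.
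\begin{itemize}
\item[(i)] The algebra $A$ is contained in a division $k$-algebra $D$, which is generated as a division $k$-algebra by $x_{1},\dots,x_{n}$.
\item[(ii)] No morphism from $A$ to a rank ultraproduct of matrix algebras over $k$, or over an extension field of $k$, sends $x_{1}$ to an invertible element.
\end{itemize}
In particular, $D$ is a finitely generated division algebra which is not linear sofic.
\end{theorem}
\begin{proof}
Take $\varepsilon=1/2$, $p=\lfloor n/2\rfloor$ and $q=\lceil n/2\rceil$.
For $n$ large, Theorem \ref{thm:generic} applies with $r=pq$.
Index the tuple $\rho^{0}$ as $(\rho^{0}_{ij})$, and consider the line in $\mathcal{P}$ given by
\[ \rho_{ij}(t)=[z_{j},y_{i}]+t\big(\rho^{0}_{ij}-[z_{j},y_{i}]\big). \]
It is defined over $\QQ$ and it passes through $\rho^{0}$.
So each exceptional subset of Theorem \ref{thm:generic} meets it only at finitely many values of $t$, all of them algebraic over $\QQ$.
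Choose $\tau\in k$ transcendental over $\QQ$, and set $A=A(\rho(\tau))$.
Then $A$ has a gap of size $\sqrt{n}$, and so do all its extensions of scalars.

Complete $\tau$ to a transcendence basis $\{\tau\}\sqcup\Sigma$ of $k$ over $\QQ$, and let $k_{0}$ be an algebraic closure of $\QQ(\Sigma)$.
Since $\Omega$ is algebraically closed, the embedding $\QQ(\Sigma)(\tau)\to\Omega$ sending $\tau$ to $t$ extends to $k$.
By Proposition \ref{prop:embedding}, $A\otimes_{k}\Omega$ embeds in a division $\Omega$-algebra.
Let $D$ be the division $k$-subalgebra generated by $A$.
This proves (i).

The same proposition shows that the Hilbert series of $A$ is $(1-nt+rt^{2})^{-1}$.
An algebra with $n$ generators and $r$ quadratic relations that has this Hilbert series has global dimension at most two (see \cite{A1}, Thm.~2.6 and 2.12).
Hence $A$ is Koszul of global dimension two.

Finally, suppose that a morphism as in (ii) exists, and lift the images of the generators to tuples $X^{i}$ of $h_{i}\times h_{i}$ matrices.
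The relations hold in the ultraproduct and $x_{1}$ is invertible there, so the left member of \eqref{eq:rank}, evaluated at $X^{i}$ and divided by $h_{i}$, tends to zero along $\omega$.
This contradicts Proposition \ref{prop:consequences} (iii), and proves (ii).
Since $x_{1}$ is invertible in $D$, there is no morphism from $D$ to a rank ultraproduct.
\end{proof}

A representation $\pi$ of a $k$-algebra on $k^{h}$ defines a Sylvester rank function, namely $Y\mapsto\rk\pi(Y)/h$ for $Y$ a matrix over the algebra.
We call these rank functions \emph{finite dimensional}.

\begin{corollary}
For $k$ and $n$ as in Theorem \ref{thm:division}, the free algebra $k\langle x_{1},\dots,x_{n}\rangle$ has an integer valued Sylvester rank function which is not a pointwise limit of finite dimensional ones.
\end{corollary}
\begin{proof}
Take the rank over $D$ of the image of a matrix.
This function is $1$ on $x_{1}$ and $0$ on the relations $\rho_{ij}(\tau)$.
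By \eqref{eq:rank}, every finite dimensional rank function $\mathrm{r}$, and hence every limit of them, satisfies
$1-\mathrm{r}(x_{1})+\sum_{i,j}\mathrm{r}(\rho_{ij}(\tau))\geq\kappa>0$.
\end{proof}

\begin{remark}
Theorem \ref{thm:division} concerns $k$-linear approximations, as the definition of a linear sofic algebra requires, and its proof uses that $\tau$ acts as a transcendental scalar.
We do not know whether there is a division algebra over $\QQ$, or over a field of positive characteristic, which is not linear sofic over that field.
\end{remark}

\end{document}
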